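\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{exmp}[theorem]{Example}
\newtheorem{hyp}{Hypothesis}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ind}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\lc}{\preccurlyeq}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\HL}{\textup{(\textbf{H}$_{\mathrm{Lip}}$)}}
\newcommand{\HT}{\textup{(\textbf{H}$_{\mathrm{Tail}}$)}}
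\newcommand{\HM}{\textup{(\textbf{H}$_{\mathrm{Mart}}$)}}

\begin{document}
\title{On Kurtz's strong diffusion approximation for arbitrary jump kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study density dependent Markov processes in $\RR^d$, which make jumps of size $1/N$ at a rate of order $N$. When there are finitely many jump types, Kurtz showed in 1978 that such a process can be coupled with its diffusion approximation with a uniform error of order $(\log N)/N$. We prove that this optimal rate holds for jump kernels with arbitrary support and exponential tails. The kernel need only be measurable in the state: regularity is required of its first two moments alone. The covariance may be any bounded, Lipschitz and uniformly elliptic matrix field, and it may also degenerate as in Kurtz's theorem, which is recovered as a special case.
The main difficulty is that the process can no longer be written in terms of finitely many Poisson processes. We replace this representation by a Koml\'os--Major--Tusn\'ady theorem for martingales. It states that orthogonal martingales with exponentially integrable increments and predictable brackets at most $n$ stay within $O(\log n)$ of independent Brownian motions run at these brackets. No independence, stationarity or mixing is assumed.

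\medskip\noindent\textbf{\textit{Keywords---}} density dependent Markov processes; diffusion approximation; strong rate of convergence; Koml\'os--Major--Tusn\'ady coupling; martingales; superposition principle
\end{abstract}

\tableofcontents

\section{Introduction}

The object of this paper is the family of Markov jump processes $X^N$ in $\RR^d$ with generators
\begin{equation}\label{eq:gen}
\mathcal{L}_Nf(x)=N\int_{\RR^d}\Big(f\big(x+\tfrac zN\big)-f(x)\Big)\,\nu(x,dz),
\end{equation}
where $N$ is the size of the system and $\nu$ is a jump kernel. Setting
\[
F(x)=\int z\,\nu(x,dz),\qquad \Sigma(x)=\int zz^{\top}\nu(x,dz),
\]
the diffusion approximation of $X^N$ is
\begin{equation}\label{eq:diff_intro}
dY^N_t=F(Y^N_t)\,dt+N^{-1/2}\,\Sigma(Y^N_t)^{1/2}\,dW_t .
\end{equation}
We ask how close the paths of $X^N$ and $Y^N$ can be made on $[0,T]$ by constructing them on one probability space.

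Kurtz \cite{kurtz} obtained the rate $(\log N)/N$ when $\nu(x,\cdot)$ is carried by a fixed finite set, with Lipschitz weights. Equation \eqref{eq:diff_intro} only involves $F$ and $\Sigma$, so it is natural to ask whether conditions on these two functions and on the tails of $\nu$ are enough for the same conclusion. We show that they are.

\subsection{Motivations from population models}

\paragraph{Events with a random outcome.} Proteins are often produced in bursts, whose size is modelled by a continuous random variable \cite{friedman}. Batch arrivals in queues and claims in insurance have the same feature. If the law of the size reacts to the state of the system, there is a continuum of jump types, and their relative frequencies change along the path.

\paragraph{Kernels with no regularity.} The measures $\nu(x,\cdot)$ may be mutually singular, as for the uniform law on an ellipse that depends on $x$. They may also depend on $x$ in a discontinuous way, for instance through a parity constraint or a threshold rule. A modeller who has only fitted a mean and a covariance needs an error bound that is insensitive to such details.

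\subsection{Strong approximation of jump processes and martingales}

\paragraph{The time-change approach.} If $\nu(x,\cdot)=\sum_{l\le m}\lambda_l(x)\delta_{v_l}$, then $X^N$ is driven by $m$ independent Poisson processes, read at the random times $N\int_0^t\lambda_l(X^N_s)ds$. Kurtz replaces each of them by a Brownian motion with drift, using the theorem of Koml\'os, Major and Tusn\'ady (KMT) \cite{kmt}; see \cite{kurtz} and \cite[Chapter 11]{ek}. Prodhomme \cite{prodhomme} carried the method to very long time intervals near a stable equilibrium. Each jump type brings its own error, so countably many types call for summability conditions, and a continuum of types is out of reach of this argument.

\paragraph{Freezing the state.} When the kernel is regular in $x$, one may freeze the state and use results for independent summands, such as those of Sakhanenko \cite{sakhanenko} and Zaitsev \cite{zaitsev}. Gaussian couplings of frozen increments were used by Fournier \cite{fournier} for the small-jump approximation of Asmussen and Rosi\'nski \cite{ar}, and by Kifer \cite{kifer} for difference equations in the diffusive scaling. Szczegot \cite{szczegot} couples density dependent chains with Gaussian processes under a smoothness condition on the kernel. In our setting the kernel cannot be frozen, even for a short time.

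\paragraph{Martingale embeddings.} The remaining structure is the martingale property. Using the Skorokhod embedding, Strassen \cite{strassen} showed that a real martingale follows a Brownian motion run at its predictable bracket. For bounded increments and a bracket of size $n$, the error is $n^{1/4}$ up to logarithms, and this embedding does no better for independent summands \cite{kiefer}. For \eqref{eq:gen} in dimension one, this corresponds to the rate $N^{-3/4}$. Vector-valued martingales are treated by Monrad and Philipp \cite{monrad}. Logarithmic errors are known for the law at a single time when the conditional variances are deterministic \cite{bolthausen,rollin}. For whole paths, the extensions of KMT to dependent sequences rely on regeneration or on a decay of dependence \cite{blw,mr,sharp}. We are not aware of an earlier logarithmic bound for the paths of general martingales.

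\subsection{Plan of the paper and ideas of the proofs}

Section \ref{sec:prelim} gives the hypotheses and some examples.

Section \ref{sec:mart} proves a KMT theorem for orthogonal martingales. Starting from a Brownian path, we replace its increments one after the other by those of the martingale. As in Lindeberg's method \cite{bolthausen}, the Gaussian future provides smoothness and only third-order terms remain. We rewrite these terms as a velocity field on the space of paths. Transport bounds obtained by integrating a velocity along an interpolation appear in \cite{lnp,bonis}. The point here is that the velocity can be localised: replacing one increment moves the path by about $1/r$ at $r$ units of time later, and these moves add up to $\log n$. The final summation over dyadic scales is in the spirit of \cite{kmt,chatterjee}.

Section \ref{sec:kurtz} splits the martingale part of $X^N$ into orthogonal components. The proof then ends with the time-change and Gronwall argument of \cite{kurtz}. Three elementary lemmas are proved in Appendix \ref{app}.

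\subsection{Summary of the results}

The precise assumptions are given in Sections \ref{sec:prelim} and \ref{sec:mart}. For every $q\ge1$, Theorem \ref{thm:kurtz} provides a coupling such that
\[
\Big\|\sup_{t\le T}|X^N_t-Y^N_t|\Big\|_{L^q(\Omega)}\le C\,\frac{\log N}{N}.
\]
It applies in particular when $F$ and $\Sigma$ are Lipschitz, $\Sigma$ is bounded and uniformly elliptic, and the jumps have exponential tails uniformly in $x$. The rate is optimal (Lemma \ref{lem:opt}).

The main tool is Theorem \ref{thm:mart}. If $M^1,\dots,M^m$ are orthogonal martingales with bounded increments, or more generally satisfy \HM, and their predictable brackets $V^1,\dots,V^m$ are at most $n$, then there are independent Brownian motions such that
\[
\max_{a,k}\big|M^a_k-B^a(V^a_k)\big|\le C\log n
\]
with probability at least $1-Cn^{-q}$. The brackets are random and need not be comparable with each other.

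\subsection*{Notations}

\noindent$\bullet$ $|\cdot|$ is the Euclidean norm, $\|\cdot\|_\infty$ the maximum norm, and $S^+$ the Moore--Penrose inverse of a matrix $S$.

\smallskip\noindent$\bullet$ $x\lc y$ means $x\le Cy$, where $C$ depends only on $q$, $T$, the dimensions and the data in the hypotheses. It never depends on $N$, on $n$ or on the number of steps of a martingale. The letter $C$ denotes constants of the same kind.

\smallskip\noindent$\bullet$ An event holds \emph{with high probability} (w.h.p.) if its complement has probability $\lc n^{-q}$, or $\lc N^{-q}$ in Section \ref{sec:kurtz}.

\section{Preliminaries and hypotheses}\label{sec:prelim}

\subsection{The jump process and the diffusion}

Let $E\subset\RR^d$ be closed and let $\nu$ be a Borel kernel from $E$ to $\RR^d\setminus\{0\}$. Both may depend on $N$. We consider any adapted c\`adl\`ag process with values in $E$ of the form
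\begin{equation}\label{eq:X}
X^N_t=x_0+\int_0^tF(X^N_s)\,ds+\frac1N\,\sM_t,\qquad t\in[0,T],
\end{equation}
where $\sM$ is a purely discontinuous local martingale, started at $0$, whose jump measure has compensator $N\nu(X^N_{t^-},dz)\,dt$. The generator \eqref{eq:gen} corresponds to $F=\int z\,\nu(\cdot,dz)$, but this relation is not needed, and $\nu(x,\cdot)$ may have infinite mass.

\begin{hyp}[Lipschitz moments \HL]
The map $F:\RR^d\to\RR^d$ is Lipschitz. There are vectors $v_1,\dots,v_m\in\RR^d$ and bounded Lipschitz functions $\lambda_1,\dots,\lambda_m:\RR^d\to[0,\infty)$ such that
\begin{equation}\label{eq:poly}
\Sigma(x):=\int zz^\top\nu(x,dz)=\sum_{l=1}^m\lambda_l(x)\,v_lv_l^\top,\qquad x\in E.
\end{equation}
\end{hyp}

The vectors $v_l$ only serve to describe the matrix $\Sigma$. They need not be possible jumps of the process.

\begin{hyp}[Exponential tails \HT]
There are $\delta>0$ and $A\ge2$ such that
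\[
\int\langle y,z\rangle^2e^{\delta|z|}\,\nu(x,dz)\le A\,\langle y,\Sigma(x)y\rangle,\qquad x\in E,\ y\in\RR^d .
\]
\end{hyp}

This condition always holds when the jumps are bounded. We write the diffusion \eqref{eq:diff_intro} in the form
\begin{equation}\label{eq:Y}
Y^N_t=x_0+\int_0^tF(Y^N_s)\,ds+\frac1{\sqrt N}\sum_{l=1}^mv_l\int_0^t\sqrt{\lambda_l(Y^N_s)}\,dW^l_s ,
\end{equation}
with independent Brownian motions $W^l$. The coefficients are continuous with linear growth, so weak solutions exist. Our result applies to each of them, and uniqueness is not required.

\subsection{Admissible kernels}

In the elliptic case, \eqref{eq:poly} is no restriction. This is a form of the Motzkin--Wasow lemma \cite{mw}, proved in Appendix \ref{app:mw}.

\begin{lemma}[\bf Elliptic covariances]\label{lem:mw}
If $\Sigma$ is Lipschitz on $E$ and takes its values in a compact set of positive definite matrices, then it has a representation \eqref{eq:poly} with bounded Lipschitz $\lambda_l\ge0$.
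\end{lemma}

\begin{exmp}
Given a Lipschitz drift $F$, both hypotheses hold in each of the following cases.
\begin{itemize}
\item[(a)] Kurtz's setting: $\nu(x,\cdot)=\sum_{l\le m}\lambda_l(x)\delta_{v_l}$ with bounded Lipschitz rates.
\item[(b)] Any Borel kernel such that $\Sigma$ is Lipschitz and uniformly elliptic, and $\sup_x\int|z|^2e^{\delta|z|}\nu(x,dz)<\infty$.
\item[(c)] Any finite sum $\sum_r\beta_r(x)\nu_r(x,dz)$, where the rates $\beta_r\ge0$ are bounded and Lipschitz, and each $\nu_r$ is of type (b) within a fixed subspace of $\RR^d$. This describes a reaction network in which every reaction has a random outcome depending on the state. The rates may vanish.
\end{itemize}
\end{exmp}

\section{Strong approximation of martingales}\label{sec:mart}

\subsection{Main result}

Let $M_k=\xi_1+\dots+\xi_k$, $0\le k\le K$, be a square integrable martingale in $\RR^m$ for a filtration $(\cF_k)$. For $1\le a\le m$ we set
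\[
\rho^a_k=\EE[(\xi^a_k)^2\,|\,\cF_{k-1}],\qquad V^a_k=\rho^a_1+\dots+\rho^a_k .
\]
The moment condition below is a conditional analogue of the one in \cite{sakhanenko}.

\begin{hyp}[Orthogonality and conditional tails \HM]
There is $A\ge2$ such that, for all $k$, all $a$ and all $b\ne a$,
\[
\EE[\xi^a_k\xi^b_k\,|\,\cF_{k-1}]=0,\qquad \EE\big[(\xi^a_k)^2e^{|\xi_k|}\,\big|\,\cF_{k-1}\big]\le A\rho^a_k .
\]
\end{hyp}

\begin{theorem}[\bf KMT coupling for orthogonal martingales]\label{thm:mart}
Let $q\ge1$ and $n\ge2$. Assume \HM\ and $\max_aV^a_K\le n$ a.s. On an extension of the probability space there are independent standard Brownian motions $B^1,\dots,B^m$ such that
\[
\PP\Big(\max_{a\le m}\max_{k\le K}\big|M^a_k-B^a(V^a_k)\big|>C\log n\Big)\le Cn^{-q},
\]
where $C$ depends only on $m$, $A$ and $q$.
\end{theorem}

For $m=1$, \HM\ holds for every martingale with increments bounded by $1$. The theorem then replaces the error $n^{1/4}$ of the Skorokhod embedding by $\log n$. We shall use it in the following continuous-time form.

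\begin{corollary}[\bf Continuous time]\label{cor:cont}
Let $q\ge1$ and $n\ge2$. Let $(M_t)_{t\le T}$ be a c\`adl\`ag square integrable martingale in $\RR^m$ with $M_0=0$, whose jump measure has compensator $\kappa_t(dz)\,dt$. Assume that, for all $a,b$,
\[
\langle M^a,M^b\rangle_t=\ind{a=b}\int_0^t\rho^a_s\,ds,\qquad 0\le\rho^a_t\le n,\qquad\int(z^a)^2e^{|z|}\kappa_t(dz)\le A\rho^a_t .
\]
On an extension of the probability space there are independent standard Brownian motions such that, w.h.p.,
\[
\max_{a\le m}\sup_{t\le T}\big|M^a_t-B^a(\langle M^a\rangle_t)\big|\lc\log n .
\]
\end{corollary}

\subsection{Preamble to the proofs}

The coupling will be produced by the following result; see also \cite[Theorem 8.2.1]{ags}.

\begin{theorem}[\bf Superposition principle, Theorem 3.4 in \cite{ac}]\label{thm:sup}
Let $(\mu_t)_{t\in[0,K]}$ be a weakly continuous family of probability measures on a Euclidean space. Let $\bv$ be a time-dependent Borel vector field with $\int_0^K\!\int|\bv_t|\,d\mu_t\,dt<\infty$. Assume that for all $\Phi\in C_c^\infty$ and all $t$,
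\[
\int\Phi\,d\mu_t-\int\Phi\,d\mu_0=\int_0^t\!\int\bv_s\cdot\nabla\Phi\,d\mu_s\,ds .
\]
Then there is a random absolutely continuous curve $(S_t)$ such that $S_t$ has law $\mu_t$ for every $t$ and, almost surely, $\dot S_t=\bv_t(S_t)$ for almost every $t$.
\end{theorem}

Couplings are glued by the transfer theorem \cite[Theorem 6.10]{kallenberg}. It says that if $\zeta$ and $\zeta'$ have the same law and $\chi'$ takes values in a Polish space, then an extension of the space of $\zeta$ carries a variable $\chi$ such that $(\zeta,\chi)$ and $(\zeta',\chi')$ have the same law.

Finally, for a Brownian motion $B$ and any fixed $R\ge1$, w.h.p.
\begin{equation}\label{eq:mod}
|B(s)-B(s')|\le C\log n+|s-s'|\qquad\text{for all }s,s'\in[0,Rn],
\end{equation}
where the constants also depend on $R$. Indeed $\PP(|B(u)|>x+u)\le2e^{-2x}$ for $x,u>0$, so that \eqref{eq:mod} follows from a union bound over pairs of integers and over the oscillations of $B$ on unit intervals.

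\subsection{Proof of Theorem \ref{thm:mart}}

\subsubsection{Rescaling and interpolation}

We may assume that $n$ is large. Set
\[
p=50(q+2)\log n,\qquad \eta=\frac{c}{\sqrt p},\qquad 0<c\le\min\Big(\frac13,\frac1{2\sqrt m}\Big).
\]
The constant $c$ is fixed in Section \ref{sss:end}. Until then, no constant depends on it. We replace $M$ by $\eta M$ and keep the same notation. We still have $V^a_K\le n$, and now
\begin{equation}\label{eq:mom}
\EE\big[(\xi^a_k)^2e^{|\xi_k|/\eta}\,\big|\,\cF_{k-1}\big]\le A\rho^a_k .
\end{equation}
It is enough to obtain an error $\lc\sqrt p$ for the rescaled martingale. By Brownian scaling, this gives an error $\lc\sqrt p/\eta=p/c$ for the original one.

We record two consequences of \eqref{eq:mom}:
\begin{equation}\label{eq:basic}
\rho^a_k\le(\eta\log A)^2\le1,\qquad\qquad \EE\big[e^{x\xi^a_k}\,\big|\,\cF_{k-1}\big]\le e^{Ax^2\rho^a_k/2}\quad\text{for }|x|\le1/\eta .
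\end{equation}
The first is Jensen's inequality for the convex map $x\mapsto xe^{\sqrt x/\eta}$. The second follows from $e^y\le1+y+\frac12y^2e^{|y|}$.

Let $J=\lceil\log_2n\rceil$ and $\cG=\{1,\dots,m\}\times\{1,\dots,2^{J+2}\}$. The coordinates of $x\in\RR^\cG$ are written $x^a(i)$. A path $[0,\infty)\to\RR^m$ is viewed as an element of $\RR^\cG$ by sampling it at the integers. Let $B$ be a Brownian motion in $\RR^m$ and $U$ a standard Gaussian vector in $\RR^\cG$, with $B$, $U$ and $\cF_K$ independent.

Let $e^a_k$ be the path whose only non-zero component is the $a$-th one, equal to
\[
s\mapsto\frac{(s-V^a_{k-1})\vee0}{\rho^a_k}\wedge1 .
\]
If $\rho^a_k=0$, then $\xi^a_k=0$ and we put $e^a_k=0$. For $y\in\RR^m$ we write $e_k(y)=\sum_ay^ae^a_k$. Set
\[
g^a_k=B^a(V^a_k)-B^a(V^a_{k-1}),\qquad P_k=B+\sum_{l\le k}e_l(\xi_l-g_l).
\]
Then $P_0=B$ and $P^a_K(V^a_k)=M^a_k$ for all $k$. For $t=k-1+\theta$ with $\theta\in[0,1]$, we define two elements of $\RR^\cG$:
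\[
Y_t=P_{k-1}-e_k(g_k)+\sqrt{1-\theta}\;e_k(g_k)+U,\qquad H_t=Y_t+\sqrt\theta\;e_k(\xi_k).
\]
We only use $Y_t$ for non-integer $t$. The process $H$ is continuous, with $H_0=B+U$ and $H_K=P_K+U$. Our aim is to couple the laws of $H_0$ and $H_K$ within distance $\sqrt p$ in the maximum norm.

\subsubsection{Decomposition over dyadic scales}

Fix a step $k$. Let $s^a_k=\lfloor V^a_{k-1}\rfloor+2$, so that $s^a_k>V^a_k$ by \eqref{eq:basic}. The Cameron--Martin space of $(B,U)$ consists of the pairs $h=(h^B,h^U)$ with $h^B(0)=0$ and $\|h\|^2=\int|\dot h^B|^2+|h^U|^2<\infty$. We denote by $w(h)$ the associated centred Gaussian variable, of variance $\|h\|^2$. If each component $h^{B,a}$ vanishes on $[0,V^a_k]$, then translating $(B,U)$ by $h$ translates $Y_t$ by $\widehat h=h^B+h^U\in\RR^\cG$.

For each $a$ with $\rho^a_k>0$ and $1\le j\le J$, let $h^a_j$ have $U$-part zero, and $B$-part carried by the component $a$ and equal to
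\[
s\mapsto\frac{(s-s^a_k)\vee0}{2^j}\wedge1 .
\]
We also set $h^a_0=h^a_1+(0,e^a_k-\widehat h^a_1)$. The vector $e^a_k-\widehat h^a_1$ has at most three non-zero coordinates, all in $[0,1]$. Hence
\[
\|h^a_j\|\le2\cdot2^{-j/2},\qquad0\le j\le J .
\]
Write $r^a_j=\widehat h^a_j$ for $j\le J$ and $r^a_{J+1}=0$, so that $r^a_0=e^a_k$. For $0\le j\le J$, the vector $r^a_j-r^a_{j+1}$ is carried by the component $a$ and satisfies
\begin{equation}\label{eq:bump}
|(r^a_j-r^a_{j+1})(i)|\le\ind{0<i-V^a_{k-1}\le2^{j+2}} .
\end{equation}
For $j=J$ this uses that the grid stops at $2^{J+2}$.

The next lemma writes a third derivative as a sum of terms in which one direction is localised as in \eqref{eq:bump} and the two others have a small Cameron--Martin norm. The exponent $2/3$ in its proof is what allows the variances $\rho^a_k$ to be of different orders.

\begin{lemma}\label{lem:stages}
Let $(a_1,a_2,a_3)$ be a triple of components with positive variances $\rho^{a_1}_k,\rho^{a_2}_k,\rho^{a_3}_k$, the largest of which is $\rho_{\max}$. There is a finite $\cF_{k-1}$-measurable list of \emph{stages} $\sigma=(a,j;a',j';a'',j'')$, where $(a,a',a'')$ is a permutation of the triple and $0\le j,j',j''\le J$, with the following properties.
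\begin{itemize}
\item[(i)] For every symmetric trilinear form $\mathcal T$ on $\RR^\cG$,
\[
\mathcal T[e^{a_1}_k,e^{a_2}_k,e^{a_3}_k]=\sum_\sigma\mathcal T\big[r^a_j-r^a_{j+1},\,r^{a'}_{j'},\,r^{a''}_{j''}\big].
\]
\item[(ii)] At most three stages share the same value of $j$.
\item[(iii)] The weight $\omega_\sigma=\big(\rho^{a_1}_k\rho^{a_2}_k\rho^{a_3}_k/\rho_{\max}\big)^{1/2}\,2^{-(j'+j'')/2}$ satisfies
\[
\omega_\sigma\le2\,\rho^a_k\,2^{-j}\,2^{-\max(|j-j'|,|j-j''|)/4}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Start from the levels $(j_1,j_2,j_3)=(0,0,0)$. At each stage, select the first slot $\iota\in\{1,2,3\}$ that minimises $2^{j_\iota}(\rho^{a_\iota}_k)^{-2/3}$, and increase its level by one. Stop when a level reaches $J+1$. A stage records the component $a$ and the level $j$ of the selected slot before the increase, followed by those of the two other slots. Then (i) is a telescoping sum and (ii) is clear.

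For (iii), let $x'=\rho^{a'}_k/\rho^a_k$, $x''=\rho^{a''}_k/\rho^a_k$ and $\bar x=\max(1,x',x'')$. Let $R$ be the ratio of the largest to the smallest of the three variances. The selection rule gives $2^{j'}\ge2^j(x')^{2/3}$. If $j'\ge1$, the same rule, applied when that slot was last selected, gives $2^{j'-1}\le2^j(x')^{2/3}$. If $j'=0$, then $j'\le j$. In all cases $2^{|j-j'|}\le2R^{2/3}$. The same bounds hold for $j''$. Therefore
\[
\omega_\sigma\le\rho^a_k\Big(\frac{x'x''}{\bar x}\Big)^{1/2}\,2^{-j}(x'x'')^{-1/3}=\rho^a_k2^{-j}\Big(\frac1{\bar x}\cdot\frac{x'}{\bar x}\cdot\frac{x''}{\bar x}\Big)^{1/6}\le\rho^a_k2^{-j}R^{-1/6},
\]
and (iii) follows.
\end{proof}

Let $\mathcal S_k$ be the list of all the stages of step $k$, over all triples. We call \emph{window of level} $j$ a triple $I=(b,s,j)$ with $1\le b\le m$, $1\le s\le2^J+2$ and $0\le j\le J$. For $x\in\RR^\cG$ we set
\[
\Delta_I(x)=2^{-j/2}\big(x^b(s+2^j)-x^b(s)\big),\qquad\Psi_I(x)=1+\Delta_I(x)^2+p\,2^{-j}.
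\]
A stage $\sigma\in\mathcal S_k$ determines two windows, $I'_\sigma=(a',s^{a'}_k,j')$ and $I''_\sigma=(a'',s^{a''}_k,j'')$.

We now introduce a process $\Lambda$ which records how much each window contributes to the motion of each coordinate. Let $\Lambda_0=0$ and, for $(a,i)\in\cG$ and $t\in(k-1,k)$,
\begin{equation}\label{eq:Lambda}
\dot\Lambda^{a,i}_t(I)=\sum_{\sigma=(a,j;\dots)\in\mathcal S_k}\omega_\sigma\,\ind{0<i-V^a_{k-1}\le2^{j+2}}\big(\ind{I=I'_\sigma}+\ind{I=I''_\sigma}\big),
\end{equation}
where the sum runs over the stages whose first component is $a$. The process $\Lambda$ is continuous and non-decreasing, and $\Lambda_t$ is $\cF_{k-1}$-measurable for $t\le k$. Since $\sum_k\rho^a_k\ind{0<i-V^a_{k-1}\le2^{j+2}}\le2^{j+2}+1$, parts (ii) and (iii) of Lemma \ref{lem:stages} give, for all $(a,i)$ and all $j'$,
\begin{equation}\label{eq:mass}
\sum_{I\text{ of level }j'}\Lambda^{a,i}_K(I)\le C\sum_{j\ge0}2^{-|j-j'|/4}\le C_0,
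\end{equation}
where $C_0$ depends only on $m$. They also give
\begin{equation}\label{eq:total}
\sum_{k}\sum_{\sigma\in\mathcal S_k}\omega_\sigma\lc n .
\end{equation}

\subsubsection{The continuity equation}

Let $\mu_t$ be the law of $(\Lambda_t,H_t)$. We denote the points of the state space by $(\ell,x)$.

\begin{lemma}\label{lem:velocity}
The family $(\mu_t)$ satisfies the assumptions of Theorem \ref{thm:sup} with a field $\bv=(\bv^\Lambda,\bv^H)$ such that $\bv^\Lambda\ge0$ and, $d\mu_t\,dt$-almost everywhere,
\begin{equation}\label{eq:vel}
|\bv^{H,a}_t(i)|\le C\eta\sum_I\bv^{\Lambda,a,i}_t(I)\,\Psi_I(x)+\beta_t,\qquad(a,i)\in\cG .
\end{equation}
Here $\beta_t=\beta_t(\ell,x)\ge0$ and $\int_0^K\!\int\beta_t\,d\mu_t\,dt\lc n^{-q}$.
\end{lemma}

\begin{proof}
Let $t=k-1+\theta$ with $0<\theta<1$, and let $\Phi\in C_c^\infty$. We write $\partial_a$ for the derivative in $x$ along $e^a_k$, $\varpi_k$ for the law of $\xi_k$ given $\cF_{k-1}$, and $\EE^\circ$ for the expectation over $(B,U)$ alone.

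\smallskip\noindent\textbf{$\bullet$ Cancellation of the first two orders.} Given $\cF_k$, the vector $g_k$ is centred Gaussian with covariance $\mathrm{diag}(\rho_k)$, and it is independent of $P_{k-1}-e_k(g_k)$ and $U$. Gaussian integration by parts in $g_k$ gives
\[
\frac d{dt}\EE\,\Phi(\Lambda_t,H_t)=\EE\Big[\Big(\dot\Lambda_t\cdot\nabla_\ell\Phi+\frac12\sum_a\big(\theta^{-1/2}\xi^a_k\,\partial_a\Phi-\rho^a_k\,\partial^2_a\Phi\big)\Big)(\Lambda_t,H_t)\Big].
\]
We expand $\partial_a\Phi$ and $\partial_a^2\Phi$ around $Y_t$. Given $\cF_{k-1}$ and $(B,U)$, the pair $(\Lambda_t,Y_t)$ is known, while $\xi_k$ is centred with covariance $\mathrm{diag}(\rho_k)$. The terms with first and second derivatives thus cancel, and the contribution of the sum over $a$ equals
\begin{equation}\label{eq:third}
\frac{\sqrt\theta}2\sum_{a_1,a_2,a_3}\EE\int_0^1\!\!\int\gamma_u(z)\;\partial_{a_1}\partial_{a_2}\partial_{a_3}\Phi\big(\Lambda_t,Y_t+e_k(u\sqrt\theta z)\big)\,\varpi_k(dz)\,du,
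\end{equation}
where $\gamma_u(z)=\big((1-u)z^{a_1}z^{a_2}-\rho^{a_1}_k\ind{a_1=a_2}\big)z^{a_3}$. Only triples with positive variances contribute. We claim that
\begin{equation}\label{eq:gamma}
\int|\gamma_u(z)|\,(1+|z|^2)\,e^{|z|/(2\eta)}\,\varpi_k(dz)\lc\eta\,\big(\rho^{a_1}_k\rho^{a_2}_k\rho^{a_3}_k/\rho_{\max}\big)^{1/2}.
\end{equation}
In the cubic term, bound the factor with the largest variance by $|z|$ and use $|z|(1+|z|^2)e^{|z|/(2\eta)}\lc\eta e^{|z|/\eta}$. The Cauchy--Schwarz inequality and \eqref{eq:mom} then handle the two other factors. For the linear term, \eqref{eq:mom} and \eqref{eq:basic} give
\[
\int e^{|z|/\eta}\varpi_k(dz)\le e+\eta^{-2}\int|z|^2e^{|z|/\eta}\varpi_k(dz)\lc1 .
\]
By Cauchy--Schwarz this term is $\lc(\rho^{a_1}_k\rho^{a_2}_k\rho^{a_3}_k)^{1/2}$, and $\rho_{\max}^{1/2}\lc\eta$. This proves \eqref{eq:gamma}.

\smallskip\noindent\textbf{$\bullet$ From third derivatives to a flux.} For $y\in\RR^m$ vanishing on the components with $\rho^a_k=0$, set
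\[
h(y)=\sum_ay^ah^a_0,\qquad L(y)=\exp\big(w(h(y))-\tfrac12\|h(y)\|^2\big).
\]
Then $\widehat{h(y)}=e_k(y)$ and $\|h(y)\|\le2|y|$. For $h$ in the span of the $h^a_j$, the Cameron--Martin formula reads $\EE^\circ f(Y_t+\widehat h)=\EE^\circ[f(Y_t)e^{w(h)-\|h\|^2/2}]$. Given a stage $\sigma$, we differentiate it at $h=h(y)$ in the directions $h'=h^{a'}_{j'}$ and $h''=h^{a''}_{j''}$. For $f\in C_c^\infty$, this gives
\begin{equation}\label{eq:ibp}
\EE^\circ\,D^2f\big(Y_t+e_k(y)\big)\big[r^{a'}_{j'},r^{a''}_{j''}\big]=\EE^\circ\big[f(Y_t)\,L(y)\,\Xi_\sigma(y)\big],
\end{equation}
where
\[
\Xi_\sigma(y)=\big(w(h')-\langle h',h(y)\rangle\big)\big(w(h'')-\langle h'',h(y)\rangle\big)-\langle h',h''\rangle .
\]
The variables $W'=2^{j'/2}w(h')$ and $W''=2^{j''/2}w(h'')$ have variance at most $4$ under $\EE^\circ$, and
\begin{equation}\label{eq:Xi}
|\Xi_\sigma(y)|\lc2^{-(j'+j'')/2}\big(1+|y|^2+(W')^2+(W'')^2\big).
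\end{equation}
We apply Lemma \ref{lem:stages}(i) to the third derivative of $\Phi$. To each stage we then apply \eqref{eq:ibp}, with $f=(r^a_j-r^a_{j+1})\cdot\nabla_x\Phi(\Lambda_t,\cdot)$. This turns \eqref{eq:third} into $\EE[\Theta_t\cdot\nabla_x\Phi(\Lambda_t,Y_t)]$, where
\[
\Theta_t=\frac{\sqrt\theta}2\sum_{\sigma\in\mathcal S_k}(r^a_j-r^a_{j+1})\int_0^1\!\!\int\gamma_u(z)\,(L\,\Xi_\sigma)(u\sqrt\theta z)\,\varpi_k(dz)\,du ,
\]
and $\gamma_u$ refers to the triple from which $\sigma$ comes.

Set $\bar L_t=\int L(\sqrt\theta z)\,\varpi_k(dz)$. The Cameron--Martin formula gives
\begin{equation}\label{eq:flux}
\int\Phi\,d\mu_t=\EE\big[\bar L_t\,\Phi(\Lambda_t,Y_t)\big],\qquad
\frac d{dt}\int\Phi\,d\mu_t=\EE\big[\big(\bar L_t\dot\Lambda_t\cdot\nabla_\ell\Phi+\Theta_t\cdot\nabla_x\Phi\big)(\Lambda_t,Y_t)\big].
\end{equation}
Since $\varpi_k$ is centred, Jensen's inequality yields
\begin{equation}\label{eq:lower}
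\bar L_t\ge\exp\Big(-2\sum_a\rho^a_k\Big)\ge e^{-2m}.
\end{equation}

\smallskip\noindent\textbf{$\bullet$ Estimation of $\Theta_t$ on a good event.} Let $\Omega_k$ be the event that $\|U\|_\infty\le\sqrt p$ and $|w(h^a_0)|\le\sqrt p$ for all $a$ with $\rho^a_k>0$. On $\Omega_k$ we have $L(y)\le e^{\sqrt{mp}\,|y|}\le e^{|y|/(2\eta)}$.

The paths $e^{a'}_l$, $l\le k$, are constant after time $s^{a'}_k$. So if $j'\ge1$, then $W'=\Delta_{I'_\sigma}(B)=\Delta_{I'_\sigma}(Y_t)-\Delta_{I'_\sigma}(U)$. If $j'=0$, then $(W')^2\le p$ on $\Omega_k$. In both cases $1+(W')^2\lc\Psi_{I'_\sigma}(Y_t)$ on $\Omega_k$, and the same holds for $W''$. Combining \eqref{eq:bump}, \eqref{eq:gamma}, \eqref{eq:Xi} and the definition \eqref{eq:Lambda}, we obtain
\begin{equation}\label{eq:good}
|\Theta^a_t(i)|\,\mathbf 1_{\Omega_k}\lc\eta\sum_I\dot\Lambda^{a,i}_t(I)\,\Psi_I(Y_t).
\end{equation}

\smallskip\noindent\textbf{$\bullet$ Estimation of $\Theta_t$ outside the good event.} We have $\EE^\circ\mathbf 1_{\Omega_k^c}\lc ne^{-p/8}$. We claim that
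\begin{equation}\label{eq:badclaim}
\EE^\circ\Big[\mathbf 1_{\Omega^c_k}L(y)\big(1+|y|^2+(W')^2+(W'')^2\big)\Big]\lc ne^{-p/50}\,(1+|y|^2)\,e^{|y|/(2\eta)}.
\end{equation}
If $|y|\le\sqrt p/16$, then $(\EE^\circ L(y)^2)^{1/2}\le e^{2|y|^2}\le e^{p/128}$. H\"older's inequality with exponents $(4,2,4)$ gives \eqref{eq:badclaim}, because $\frac1{32}-\frac1{128}>\frac1{50}$. If $|y|>\sqrt p/16$, we drop the indicator. The left-hand side is then $\lc1+|y|^2$ by the Cameron--Martin formula, while $e^{|y|/(2\eta)}\ge e^{p/32}$. This proves the claim. With \eqref{eq:gamma}, \eqref{eq:Xi} and \eqref{eq:total}, it gives
\begin{equation}\label{eq:bad}
\sum_k\int_{k-1}^k\EE\big[\|\Theta_t\|_\infty\mathbf 1_{\Omega^c_k}\big]\,dt\lc n^2e^{-p/50}=n^{-q}.
\end{equation}

\smallskip\noindent\textbf{$\bullet$ Definition of the field.} Let $\EE_*$ be the conditional expectation given $(\Lambda_t,Y_t)=(\ell,x)$, with versions that are jointly measurable in $(t,\ell,x)$. Define
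\[
\bv^\Lambda_t=\frac{\EE_*[\bar L_t\dot\Lambda_t]}{\EE_*[\bar L_t]},\qquad\bv^H_t=\frac{\EE_*[\Theta_t]}{\EE_*[\bar L_t]},\qquad\beta_t=\frac{\EE_*[\|\Theta_t\|_\infty\mathbf 1_{\Omega^c_k}]}{\EE_*[\bar L_t]} .
\]
By \eqref{eq:flux}, $\mu_t$ has density $\EE_*[\bar L_t]$ with respect to the law of $(\Lambda_t,Y_t)$, and the continuity equation holds for non-integer $t$. The field is integrable by \eqref{eq:mass}, \eqref{eq:good} and \eqref{eq:bad}. As $(\Lambda,H)$ has continuous paths, the equation holds in integral form on $[0,K]$. By \eqref{eq:lower} we may replace $\dot\Lambda_t$ by $\bar L_t\dot\Lambda_t$ in \eqref{eq:good}, which gives \eqref{eq:vel}. The bound on $\beta$ is \eqref{eq:bad}.
\end{proof}

\subsubsection{Upper bound for the accumulated squares}

The velocity in \eqref{eq:vel} is quadratic in the path. Its total effect is measured by
\[
Q(\ell,x)=\max_{(a,i)\in\cG}\sum_I\ell^{a,i}(I)\,\Delta_I(x)^2 .
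\]
Bounding each $\Delta_I^2$ separately would give $Q\lc p\log n$. The next lemma saves the logarithm, using the fact that the windows are chosen in a predictable way.

\begin{lemma}\label{lem:Q}
W.h.p., $Q(\Lambda_K,H_K)\lc p$.
\end{lemma}

\begin{proof}
W.h.p.\ $\|U\|_\infty\le\sqrt p$, and then $Q(\Lambda_K,U)\lc p\sum_j2^{-j}$ by \eqref{eq:mass}. It remains to bound $Q(\Lambda_K,P_K)$.

Fix $(a,i)$ and a component $b$. For $\alpha\in(0,C_0)$ and $0\le j\le J$, let $k_j$ be the first integer $k\le K$ such that $\sum_s\Lambda^{a,i}_k(b,s,j)>\alpha$, with $k_j=\infty$ if there is none. Let $\zeta_j(\alpha)=\Delta_{(b,s^b_{k_j},j)}(P_K)$ if $k_j$ is finite, and $\zeta_j(\alpha)=0$ otherwise. At step $k$, the only window of component $b$ and level $j$ that can receive mass is $(b,s^b_k,j)$. By \eqref{eq:mass}, it follows that
\begin{equation}\label{eq:layer}
\sum_{s,j}\Lambda^{a,i}_K(b,s,j)\,\Delta_{(b,s,j)}(P_K)^2=\int_0^{C_0}|\zeta(\alpha)|^2\,d\alpha .
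\end{equation}

Fix $\alpha$ and a vector $\vartheta\in\RR^{J+1}$ with $|\vartheta|=2\sqrt p$. Then $\langle\vartheta,\zeta(\alpha)\rangle=\int\varphi\,dP^b_K$ for the step function
\[
\varphi=\sum_{j:\,k_j<\infty}\vartheta_j\,2^{-j/2}\,\mathbf 1_{(s^b_{k_j},\,s^b_{k_j}+2^j]} .
\]
Whatever the positions of the intervals,
\[
\int\varphi^2\le\sum_{j,j'}|\vartheta_j\vartheta_{j'}|\,2^{-|j-j'|/2}\le6|\vartheta|^2,\qquad\sup|\varphi|\le\sqrt2\,|\vartheta|\le1/\eta .
\]
Let $\bar\varphi$ be equal, on each interval $(V^b_{k-1},V^b_k]$, to the average $\bar\varphi_k$ of $\varphi$ over that interval, and to zero after $V^b_K$. We take $\bar\varphi_k=0$ if the interval is empty. Then
\[
\langle\vartheta,\zeta(\alpha)\rangle=\sum_k\bar\varphi_k\,\xi^b_k+\int(\varphi-\bar\varphi)\,dB^b .
\]
Since $\bar\varphi$ is an orthogonal projection of $\varphi$, both $\sum_k\bar\varphi_k^2\rho^b_k$ and $\int(\varphi-\bar\varphi)^2$ are at most $6|\vartheta|^2$. If $k_j\ge k$, then $s^b_{k_j}>V^b_k$. So only indices with $k_j<k$ contribute to $\bar\varphi_k$, which is therefore $\cF_{k-1}$-measurable. We first integrate over $B$ given $\cF_K$, and then use the exponential supermartingale provided by \eqref{eq:basic}. This gives
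\[
\EE\,e^{\langle\vartheta,\zeta(\alpha)\rangle}\le e^{3(1+A)|\vartheta|^2}=e^{12(1+A)p}.
\]

The unit sphere of $\RR^{J+1}$ has a $\frac12$-net with at most $5^{J+1}$ points, and $|\zeta|$ is at most twice the largest scalar product of $\zeta$ with a point of this net. As $J\lc p$, we get $\EE\,e^{\sqrt p\,|\zeta(\alpha)|}\le e^{Cp}$. Thus $\PP\big(|\zeta(\alpha)|>(C+x)\sqrt p\big)\le e^{-px}$ for $x\ge0$, so that $|\zeta(\alpha)|^2$ has norm $\lc p$ in $L^p(\Omega)$. By the inequalities of Minkowski and Markov, the quantity \eqref{eq:layer} is $\lc p$ outside an event of probability $e^{-p}$. A union bound over $(a,i)$ and $b$ ends the proof.
\end{proof}

\subsubsection{Construction of the coupling}\label{sss:end}

Let $(\widetilde\Lambda_t,Z_t)$ be the curve given by Theorem \ref{thm:sup} and Lemma \ref{lem:velocity}. The process $\widetilde\Lambda$ starts from $0$ and is non-decreasing. The pair $(\widetilde\Lambda_K,Z_K)$ has the law of $(\Lambda_K,H_K)$, so $\widetilde\Lambda_K$ satisfies \eqref{eq:mass}. By Lemma \ref{lem:Q} and Markov's inequality, w.h.p.
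\begin{equation}\label{eq:event}
Q(\widetilde\Lambda_K,Z_K)\lc p\qquad\text{and}\qquad\int_0^K\beta_t(\widetilde\Lambda_t,Z_t)\,dt\le1 .
\end{equation}
Set $D_t=\sup_{u\in[t,K]}\|Z_u-Z_K\|_\infty$. For $u\ge t$ and a window $I$ of level $j$,
\[
\Psi_I(Z_u)\le1+2\Delta_I(Z_K)^2+(p+8D_t^2)\,2^{-j}.
\]
We integrate \eqref{eq:vel} along the curve, and use \eqref{eq:mass} and $J\lc p$. On the event \eqref{eq:event} this gives
\[
D_t\le C_1\eta\,(p+D_t^2)+1\qquad\text{for all }t\in[0,K],
\]
where $C_1$ does not depend on $c$. We now fix $c$ so that, in addition, $c\le1/(4C_1)$. The value $D_t=\sqrt p$ is then impossible, since it would give $\sqrt p\le\frac12\sqrt p+1$. The function $D$ is continuous and $D_K=0$. Hence $\|Z_0-Z_K\|_\infty\le\sqrt p$ w.h.p.

Recall that $Z_K$ has the law of $P_K+U$ and $Z_0$ that of $B+U$. Applying the transfer theorem twice, we find a copy $(\widetilde B,\widetilde U)$ of $(B,U)$ on an extension of the original space such that $\|P_K+U-\widetilde B-\widetilde U\|_\infty\le\sqrt p$ w.h.p. Therefore, w.h.p.,
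\begin{equation}\label{eq:grid}
|P^a_K(i)-\widetilde B^a(i)|\le3\sqrt p\qquad\text{for all }a\text{ and all integers }0\le i\le n .
\end{equation}

It remains to pass from the integers to the times $V^a_k$. W.h.p.\ the oscillations of $B^a$ and $\widetilde B^a$ on all the intervals $[i,i+1]$, $i\le n+1$, are $\lc\sqrt p$. Since $\rho^a_k\le1$, the same then holds on $[0,n+1]$ for the linear interpolation $\sum_lg^a_le^a_l$ of $B^a$. The oscillation of $\sum_l\xi^a_le^a_l$ on $[i,i+1]$ is at most twice the maximal modulus of the martingale
\[
k\mapsto\sum_{l\le k}\xi^a_l\,\ind{i<V^a_l\le i+2},
\]
whose predictable bracket is at most $3$. By \eqref{eq:basic} with $x=\pm\sqrt p$, this maximum exceeds $(1+\frac32A)\sqrt p$ with probability at most $2e^{-p}$. So w.h.p.\ the oscillations of $P^a_K$ on the intervals $[i,i+1]$, $i\le n$, are $\lc\sqrt p$. Together with \eqref{eq:grid} and $M^a_k=P^a_K(V^a_k)$, this gives $\max_{a,k}|M^a_k-\widetilde B^a(V^a_k)|\lc\sqrt p$ w.h.p. Theorem \ref{thm:mart} is proved. \qed

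\subsection{Proof of Corollary \ref{cor:cont}}

We first add an independent standard Brownian motion to $M$. W.h.p.\ this moves the path by $\lc\log n$, and it moves the brackets by at most $T$, which is harmless by \eqref{eq:mod}. We may thus assume that $1\le\rho^a_t\le n+1$. Let $K=\lceil Tn^2\rceil$, $\tau=T/K\le n^{-2}$ and $t_k=k\tau$.

Set $\psi(x)=\exp(\frac12\sqrt{1+|x|^2})$ and $f_a(x)=(x^a)^2\psi(x)$. For $u\in[0,1]$ we have
\[
|D^2f_a(x+uz)[z,z]|\lc\psi(x)\,e^{u|z|}\big((z^a)^2+(x^a)^2|z|^2\big).
\]
The covariance rate of the continuous part of $M$ is dominated by $\mathrm{diag}(\rho_t)$. By It\^o's formula, the drift of $f_a(M_t-M_{t_{k-1}})$ at a point $x$ is therefore
\[
\lc\psi(x)\big(\rho^a_t+n(x^a)^2\big)\lc\rho^a_t+n\sum_bf_b(x),
\]
where we used $\psi\lc1+\sum_bf_b$. We sum over $a$, localise and apply Gronwall's lemma. This shows that the conditional expectation of $\sum_bf_b(M_t-M_{t_{k-1}})$ is $\lc n\tau$ for $t\in[t_{k-1},t_k]$. Returning to a single component, we get
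\[
\EE\big[f_a(M_{t_k}-M_{t_{k-1}})\,\big|\,\cF_{t_{k-1}}\big]\lc\bar\rho^a_k+n^2\tau^2\le2\bar\rho^a_k,\qquad\text{where }\bar\rho^a_k=\EE\Big[\int_{t_{k-1}}^{t_k}\rho^a_t\,dt\,\Big|\,\cF_{t_{k-1}}\Big]\ge\tau .
\]
So the martingale $(\frac12M_{t_k})_k$ satisfies \HM. Theorem \ref{thm:mart} and Brownian scaling provide independent Brownian motions such that, w.h.p., $|M^a_{t_k}-B^a(\sum_{l\le k}\bar\rho^a_l)|\lc\log n$ for all $a$ and $k$.

The sequence $\langle M^a\rangle_{t_k}-\sum_{l\le k}\bar\rho^a_l$ is a martingale with increments bounded by $(n+1)\tau$, and $K(n+1)^2\tau^2\le4T$. By Azuma's inequality it is $\lc\log n$ w.h.p. On a cell $[t_{k-1},t_k]$ the bracket increases by at most $1$, and the processes $\exp(\pm M^a-\frac{1+A}2\langle M^a\rangle)$ are supermartingales. Hence the oscillations of $M^a$ on all the cells are $\lc\log n$ w.h.p. We conclude with \eqref{eq:mod}. \qed

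\section{Strong convergence of the diffusion approximation}\label{sec:kurtz}

\subsection{Main result}

\begin{theorem}[\bf Kurtz's rate for arbitrary jump kernels]\label{thm:kurtz}
Assume \HL\ and \HT. Let $q\ge1$ and $N\ge2$. Let $X^N$ satisfy \eqref{eq:X} and let $Y^N$ be any weak solution of \eqref{eq:Y}. Then $X^N$ and $Y^N$ can be constructed on one probability space in such a way that
\[
\PP\Big(\sup_{t\le T}|X^N_t-Y^N_t|>C\,\frac{\log N}N\Big)\le CN^{-q},\qquad\quad
\Big\|\sup_{t\le T}|X^N_t-Y^N_t|\Big\|_{L^q(\Omega)}\le C\,\frac{\log N}N .
\]
The constant $C$ depends only on $q$, $T$, $x_0$, $F$, $(\lambda_l,v_l)_{l\le m}$, $\delta$ and $A$.
\end{theorem}

It is classical that the logarithm cannot be removed. We recall the argument in Appendix \ref{app:opt}.

\begin{lemma}[\bf Optimality of the rate]\label{lem:opt}
Let $d=1$, $\nu(x,\cdot)=\delta_1$ and $F=1$. For any sequence of couplings, $\sup_{t\le T}|X^N_t-Y^N_t|\ge\frac{\log N}{12N}$ with probability tending to one.
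\end{lemma}

To apply Corollary \ref{cor:cont}, we must distribute each jump among the directions $v_l$ without amplifying it, even where some $\lambda_l$ are small. This is possible by the following bound on scaled pseudoinverses, due to Stewart \cite{stewart} and Todd \cite{todd}. A proof is given in Appendix \ref{app:st}. Let $\sV$ be the $d\times m$ matrix with columns $v_l$.

\begin{lemma}\label{lem:st}
There is $\chi\ge1$, depending only on $\sV$, such that $|\sL\sV^\top y|\le\chi\,|\sV\sL\sV^\top y|$ for all $y\in\RR^d$ and all diagonal matrices $\sL$ with non-negative entries.
\end{lemma}

\subsection{Proof of Theorem \ref{thm:kurtz}}

We drop the index $N$ from $X$ and $Y$.

\paragraph{Splitting into orthogonal martingales.} For $x\in E$ set
\[
\sL(x)=\mathrm{diag}(\lambda_1(x),\dots,\lambda_m(x)),\qquad\sG(x)=\sL(x)\sV^\top\Sigma(x)^+ .
\]
Then $\Sigma=\sV\sL\sV^\top$, and $\sV\sG=\Sigma\Sigma^+$ is the orthogonal projection onto the range of $\Sigma$. By Lemma \ref{lem:st}, $|\sG(x)z|\le\chi|z|$ for all $z$. With an independent Brownian motion $\widetilde W$ in $\RR^m$, define
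\[
M_t=\int_0^t\sG(X_{s^-})\,d\sM_s+\sqrt N\int_0^t\big((\mathrm{Id}-\sG\sV)\sL^{1/2}\big)(X_s)\,d\widetilde W_s .
\]

We have $\sV M=\sM$. Indeed, the martingale $\int(\mathrm{Id}-\Sigma\Sigma^+)(X_{s^-})\,d\sM_s$ has zero bracket. Moreover $\sV(\mathrm{Id}-\sG\sV)\sL^{1/2}=(\mathrm{Id}-\Sigma\Sigma^+)\sV\sL^{1/2}=0$, because $\sV\sL^{1/2}$ and $\Sigma$ have the same range.

The matrices $\sG\Sigma\sG^\top$ and $\sG\sV\sL$ are both equal to the symmetric matrix $\sL\sV^\top\Sigma^+\sV\sL$. Hence
\begin{equation}\label{eq:split}
\sG\Sigma\sG^\top+(\mathrm{Id}-\sG\sV)\,\sL\,(\mathrm{Id}-\sG\sV)^\top=\sL .
\end{equation}
It follows that the components of $M$ are orthogonal, with $\langle M^l\rangle_t=N\int_0^t\lambda_l(X_s)\,ds$.

The jumps of $M$ are the images under $\sG(X_{s^-})$ of those of $\sM$. By \HT\ and \eqref{eq:split},
\[
\int\big((\sG(x)z)^l\big)^2\,e^{\delta|\sG(x)z|/\chi}\,\nu(x,dz)\le A\,(\sG\Sigma\sG^\top)_{ll}(x)\le A\lambda_l(x).
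\]
So Corollary \ref{cor:cont} applies to $(\delta/\chi)M$, with $n$ a constant multiple of $N$. After Brownian scaling, it provides a standard Brownian motion $B$ in $\RR^m$ such that
\begin{equation}\label{eq:repX}
X_t=x_0+\int_0^tF(X_s)\,ds+\frac1N\sum_{l=1}^mv_l\,B^l\Big(N\int_0^t\lambda_l(X_s)\,ds\Big)+\frac{R_t}N,
\end{equation}
with $\sup_{t\le T}|R_t|\lc\log N$ w.h.p.

\paragraph{Comparison with the diffusion.} From here we follow \cite{kurtz}. By Knight's theorem \cite[Chapter V, \S1]{ry}, orthogonal continuous martingales started at $0$ are, on an extension of the space, independent Brownian motions run at their brackets. Applied to $\sqrt N\int\sqrt{\lambda_l(Y_s)}\,dW^l_s$, it shows that $Y$ satisfies \eqref{eq:repX} with $R=0$, for some standard Brownian motion in $\RR^m$. By the transfer theorem, we may take this Brownian motion to be $B$.

Let $\mathcal E_t=N|X_t-Y_t|$. All the time changes take their values in $[0,CN]$. We subtract the two representations, and use \eqref{eq:mod} and the Lipschitz property of $F$ and of the $\lambda_l$. W.h.p.\ this gives
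\[
\mathcal E_t\lc\log N+\int_0^t\mathcal E_s\,ds\qquad\text{for all }t\le T .
\]
Gronwall's lemma yields the first bound of the theorem.

\paragraph{The bound in $L^q(\Omega)$.} By \HL\ and \HT, $\sup_x\int|z|^r\nu(x,dz)<\infty$ for every $r\ge2$. The standard moment inequalities for stochastic integrals and Gronwall's lemma then bound $\sup_{t\le T}|X_t|$ and $\sup_{t\le T}|Y_t|$ in $L^{2q}(\Omega)$, uniformly in $N$. We use the coupling constructed above with $2q$ in place of $q$. By the Cauchy--Schwarz inequality, the exceptional event contributes $\lc N^{-q}$ to $\EE\sup_{t\le T}|X_t-Y_t|^q$. This gives the second bound. \qed

\begin{remark}
The Markov property was not used. The kernel $\nu(X_{t^-},dz)$ may be replaced by any predictable kernel which has second moment $\Sigma(X_{t^-})$ and satisfies the inequality in \HT.
\end{remark}

\section{Concluding remarks}

Theorem \ref{thm:kurtz} shows that, under exponential tails, the drift and the covariance determine the paths of a density dependent process up to the optimal error $(\log N)/N$. In particular, two such processes with the same $F$ and $\Sigma$ can be coupled at this distance, whatever their jump laws.

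As in \cite{kmt,kurtz}, the coupling is not adapted. Ours also depends on the exponent $q$, and we do not prove an exponential tail for a single coupling. The structure \eqref{eq:poly} excludes some degenerate covariances, namely those whose range rotates with the state. We do not know whether the rate $(\log N)/N$ holds for every bounded Lipschitz covariance.

\appendix
\section{Appendix}\label{app}

\subsection{Proof of Lemma \ref{lem:mw}}\label{app:mw}

Choose finitely many vectors $u_r$ such that the matrices $u_ru_r^\top$ span the space of symmetric matrices. Let $S_0$ be positive definite. For small $\varepsilon>0$, the matrix $S_0-\varepsilon\sum_ru_ru_r^\top$ is positive definite, so it is a finite sum of matrices $vv^\top$. Thus $S_0$ is a combination, with positive coefficients, of a spanning family of such matrices. Every symmetric $S$ near $S_0$ is then a combination of the same family, with positive coefficients that can be chosen affine in $S$.

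We cover the compact set by finitely many of these neighbourhoods and use a smooth partition of unity. This gives $S=\sum_l\alpha_l(S)v_lv_l^\top$ on that set, with $\alpha_l\ge0$ smooth and compactly supported. The functions $\lambda_l=\alpha_l\circ\Sigma$ are bounded, Lipschitz and non-negative on $E$, and they extend to $\RR^d$ with the same properties. \qed

\subsection{Proof of Lemma \ref{lem:opt}}\label{app:opt}

The process $X^N$ is non-decreasing, while $N(Y^N_t-x_0)=Nt+B(Nt)$ for a Brownian motion $B$. Let $u=\frac16\log N$. On an interval of length $u$, the process $s+B(s)$ decreases by at least $u$ with probability $\PP(B(1)\ge2\sqrt u)$. For large $N$ this is at least $e^{-3u}=N^{-1/2}$. There are $\lfloor NT/u\rfloor$ disjoint such intervals in $[0,NT]$, so with probability tending to one this happens on one of them. At one of the two corresponding endpoints, $|X^N-Y^N|\ge u/(2N)$. \qed

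\subsection{Proof of Lemma \ref{lem:st}}\label{app:st}

Suppose that no such $\chi$ exists. Then there are unit vectors $\zeta_n=\sL_n\sV^\top y_n$ with $\sV\zeta_n\to0$. Along a subsequence, $\zeta_n$ converges to a unit vector $\zeta$ with $\sV\zeta=0$. Let $n$ be large and $\zeta^l\neq0$. Then $\zeta_n^l$ is non-zero and has the sign of $\zeta^l$, and so does $(\sV^\top y_n)^l$. Hence $\langle\sV^\top y_n,\zeta\rangle>0$, which contradicts $\sV\zeta=0$. \qed

\end{document}
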